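\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Tempered manifolds and Ruelle's inequality}
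\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a semisimple group over a local field, acting smoothly on a
manifold $X$. For every real $p\ge 2$, we prove that $L^2(X)$ is almost $L^p$
if and only if Ruelle's inequality between entropy and Lyapunov exponents
holds with a gain $\rho_\g/p$ along all bounded random trajectories. For
algebraic homogeneous spaces the entropy vanishes, and one obtains the
criterion of Benoist and Kobayashi in every characteristic.
\end{abstract}

\noindent
\textit{Key words and phrases.} Semisimple groups, smooth actions, tempered
representations, entropy, Lyapunov exponents.

\section{Introduction}

Let $G$ be a semisimple algebraic group over a local field and $X$ a manifold
on which $G$ acts. The square integrable half-densities on $X$ form a unitary
representation $L^2(X)$ of $G$. When $G$ is real and $X=G/H$ with $H$
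reductive, Benoist and Kobayashi \cite[Theorem 4.1]{BK1} proved, for even
integers $p$, that this representation is almost $L^p$ if and only if
\begin{equation}\label{eq:BK}
\rho_\g\le p\,\rho_{\g/\h}
\end{equation}
on a maximal split abelian subspace of $\h$. Here $\rho_V$ is half the sum of
the absolute values of the weights of $V$. The case $p=2$ characterizes
temperedness.

For real homogeneous spaces this theory is now well developed. The same
authors extended the temperedness criterion to connected subgroups and gave
geometric forms of it \cite{BK2,BK3,BK4}. The results of Samei--Wiersma
\cite{SW} and Cowling \cite{Cow} remove the parity of $p$. Discrete subgroups
were treated in rank one by Elstrodt, Patterson, Sullivan and Corlette (see
\cite{Su,Cor}) and in general by Lutsko, Weich and Wolf \cite{LWW}. The
closest work to ours is that of Benoist and Liang \cite{BL}, who express the
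best exponent $p$ for any closed subgroup $H$ through the volume growth of
$H$. Liang \cite{Li} has since characterized the tempered representations
induced from algebraic subgroups. For non-archimedean fields and reductive
$H$, see the discussion in \cite{BP}.

These results describe a representation in terms of a stabilizer. For a
general smooth action the stabilizers do not decide the matter: the free
action of $G$ on itself is tempered, while an essentially free action which
preserves a finite volume is not almost $L^p$ for any $p$. One is led to ask:
\textsl{what replaces \eqref{eq:BK} when the action is neither transitive nor
algebraic?}

This paper answers the question for all smooth actions. We read \eqref{eq:BK}
as an inequality between the Lyapunov exponents of a fixed point, and we
replace fixed points by bounded stationary random sequences
$x_{n+1}=g_nx_n$, with $x_n\in X$ and $g_n\in G$. The law $\nu$ of such a
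sequence has a fiber entropy $h(\nu)$. It also has Lyapunov exponents in $TX$
and in $\g$, and we write $\rho_X(\nu)$ and $\rho_\g(\nu)$ for half the sums
of their absolute values. Ruelle's inequality \cite{Ru,BB}, applied in both
directions of time, gives $h\le\rho_X$. We prove (Theorem \ref{thm:main})
that, for every real $p\ge2$,
\[
L^2(X)\text{ is almost }L^p
\iff
h(\nu)\le\rho_X(\nu)-\tfrac1p\,\rho_\g(\nu)\ \text{ for all }\nu .
\]
The manifold need not be compact, the action need not preserve a measure, and
the local field is arbitrary.

In rank one it is enough to test the invariant measures of one diagonal
element (Theorem \ref{thm:rank1}). For algebraic actions it is enough to test
fixed points (Theorem \ref{thm:alg}). This gives \eqref{eq:BK} for all
algebraic subgroups and all real $p\ge 2$, a statement which is known over
$\R$ by \cite{BK2,BL} and which we have not seen in positive characteristic.
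For a general action in higher rank, we do not know whether the measures
invariant under a single element suffice.

Several of our tools come from smooth ergodic theory. The difference between
exponents and entropy is familiar as a rate of escape \cite{BR,Yo}, and its
random version appears in control theory \cite{KD}. We use Pesin's charts
\cite{Pe}, and our lower bound for the entropy follows Ma\~n\'e's proof of
Pesin's formula \cite{Ma}. The main point is the construction of a measure
$\nu$ which violates the inequality. A convolution operator of large norm on
$L^2(X)$ defines a reversible Markov chain on $X$. Moving the points of this
chain by bounded elements of $G$, we make the sequence $(g_n)$ almost
deterministic, so that its randomness reappears as fiber entropy.

Chapter 2 contains the definitions and translates the almost $L^p$ property
into estimates of norms and volumes. Chapter 3 gives a local volume estimate
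along a trajectory. The criterion is stated and proved in Chapter 4. Chapter 5
applies it to groups of rank one, to algebraic actions, and to the existence
of invariant probability measures in higher rank.

\section{Preliminary results}

This chapter fixes the notation and gathers some standard facts. The letter
$M$ denotes positive constants which may change from line to line.

\subsection{Length and spherical functions}

Let $\F$ be $\R$ or a non-archimedean local field of any characteristic, with
its normalized absolute value. Complex groups and manifolds are viewed as real
ones. Let $\mathbf G$ be a connected semisimple $\F$-group, $\g$ its Lie
algebra, and $G=\mathbf G(\F)$. When $\F=\R$, we also allow $G$ to be a
subgroup of finite index in $\mathbf G(\R)$. We fix a real number $p\ge2$.

Let $P$ be a minimal parabolic subgroup of $G$, $\mathfrak n$ the Lie algebra
of its unipotent radical, and $K$ a good maximal compact subgroup, so that
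$G=KP$. We choose a $K$-invariant norm on the exterior algebra $\wedge\g$ and
set, for $g\in G$, $k\in K$, $q\in P$,
\[
\ell(g):=\log\|{\wedge}\Ad g\|,\qquad
\tau(kq):=\log|\det(\Ad q|_{\mathfrak n})|.
\]
The function $\ell$ is nonnegative, proper, subadditive and $K$-biinvariant.
One has $\tau\le\ell$ and $\tau(gq)=\tau(g)+\tau(q)$. The Cartan decomposition
and its integration formula give, for any compact neighborhood $B$ of $K$,
\begin{gather}
\ell(g^{-1})=\ell(g)+O(1),\qquad
\min_{k\in K}\tau(gk)=-\ell(g)+O(1),\label{eq:cartan}\\
\int_{BgB}dg'\ge M^{-1}e^{\ell(g)},\qquad
\int_{\ell\le R}e^{-\ell(g)}dg\le M(1+R)^M.\label{eq:haar}
\end{gather}
The spherical function $\Phi(g):=\int_Ke^{-\tau(gk)/p}dk$ satisfies
\begin{equation}\label{eq:Phi}
e^{-\ell/p}\le\Phi\le M(1+\ell)^Me^{-\ell/p}.
\end{equation}
The lower bound comes from $\tau\le \ell$. The upper bound comes from Jensen's
inequality $\Phi\le\Xi^{2/p}$ and Harish-Chandra's estimate of his function
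$\Xi$. For these facts see \cite[Chapters V and VII]{Kn} and
\cite[I.1 and II.1]{Wa}.

We call \emph{weight} a bounded, compactly supported, $K$-biinvariant Borel
function $\mu\ge0$ on $G$ with positive integral, and we set
$\widehat\mu:=\int_G\mu\,\Phi$. Since $\Phi$ is spherical, the map
$\mu\mapsto\widehat\mu$ turns convolution into multiplication.

\begin{lemma}\label{lem:conv}
For any weight $\mu$ there is $M$ such that
\[
\mu^{*n}(g)\le M\,\widehat\mu^{\,n}\,e^{-(1-1/p)\ell(g)}
\quad\text{for all $g\in G$ and $n\ge2$.}
\]
\end{lemma}

\begin{proof}
Choose a weight $\chi$ with $\chi(bg)\ge\mu(g)$ and $\chi(gb)\ge\mu(g)$ for
all $b\in B$, $g\in G$. The function $\chi*\mu^{*(n-2)}*\chi$ is at least
$\mu^{*n}(g)$ on $BgB$. Multiply it by $\Phi$, integrate over $BgB$, and use
\eqref{eq:haar} and \eqref{eq:Phi}.
\end{proof}

\subsection{Almost $L^p$ representations and decay of coefficients}

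A \emph{$G$-manifold} is a second countable Hausdorff manifold $X$ over $\F$,
of dimension $d$, with an action $G\times X\to X$. The manifold and the action
are of class $C^2$ when $\F=\R$, and analytic otherwise. We fix a distance on
$X$ which is locally bi-Lipschitz to the distance in charts, and a measure
$dx$ with positive continuous density in charts. Let $J(g,x)$ be the Jacobian
of $g$ at $x$ for this measure. The unitary representation $\pi$ of $G$ in
$L^2(X)$ is
\[
(\pi(g)\varphi)(x)=J(g^{-1},x)^{1/2}\varphi(g^{-1}x).
\]
It is \emph{almost $L^p$} if the coefficients of a dense set of vectors belong
to $L^{p+\eps}(G)$ for all $\eps>0$. It is \emph{tempered} if it is weakly
contained in $L^2(G)$. By \cite[Theorems 1 and 2]{CHH}, tempered is equivalent
to almost $L^2$.

For a Borel set $D$ and a compact set $C$ in $X$, we set
\[
\vol_g(D):=\int_DJ(g,x)^{1/2}dx,\qquad
c_C(g):=\langle\pi(g)\mathbf 1_C,\mathbf 1_C\rangle=\vol_g(C\cap g^{-1}C).
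\]
The next lemma is a variant of results in \cite{CHH,SW,Cow}. We give its
proof, which uses the spectral radius argument of \cite{CHH}, in order to
cover all local fields.

\begin{lemma}\label{lem:Lp}
The following are equivalent:
\begin{itemize}
\item[$(i)$] $L^2(X)$ is almost $L^p$;
\item[$(ii)$] $\|\pi(\mu)\|\le\widehat\mu$ for every symmetric weight $\mu$;
\item[$(iii)$] for every compact $C\subset X$, there is $M$ such that
$c_C\le M(1+\ell)^Me^{-\ell/p}$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)\Rightarrow(ii)$ Let $R$ bound $\ell$ on the support of $\mu$, let $s>p$,
and let $s'$ be the conjugate exponent. By Lemma \ref{lem:conv} and
\eqref{eq:haar},
\[
\|\mu^{*n}\|_{s'}\le Mn^M\,\widehat\mu^{\,n}\,e^{nR(1/p-1/s)}.
\]
Apply H\"older's inequality and let $s$ tend to $p$. This gives
$\limsup\langle\pi(\mu)^{2n}v,v\rangle^{1/2n}\le\widehat\mu$ for a dense set
of vectors $v$. The spectral theorem yields $(ii)$.

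$(ii)\Rightarrow(iii)$ Take $B$ symmetric and $K$-biinvariant, and let
$C':=BC$. For $b\in B$ one has $\mathbf 1_C\le M\pi(b)\mathbf 1_{C'}$. Hence
$c_C(g)\le Mc_{C'}(g')$ for all $g'$ in $BgB\cup Bg^{-1}B$. If $\mu$ is the
uniform probability density on this set, we get
$c_C(g)\le M\|\pi(\mu)\|\le M\widehat\mu$. We conclude with \eqref{eq:cartan}
and \eqref{eq:Phi}.

$(iii)\Rightarrow(i)$ The coefficients of continuous compactly supported
functions are bounded by multiples of the $c_C$, and these are in
$L^{p+\eps}(G)$ by \eqref{eq:haar}.
\end{proof}

\subsection{Random trajectories}

A \emph{trajectory} is a sequence $\omega=(x_n,g_n)_{n\in\Z}$ in $X\times G$
with $x_{n+1}=g_nx_n$. We define $g^{(n)}$, for $n\in\Z$, by $g^{(0)}=e$ and
$g^{(n+1)}=g_ng^{(n)}$. Let $\Omega$ be the space of trajectories and $\sigma$
the shift.

\begin{definition}
We denote by $\cM(X)$ the set of $\sigma$-invariant probability measures on
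$\Omega$ for which the law of $(x_0,g_0)$ has compact support.
\end{definition}

Let $\nu\in\cM(X)$. Oseledets' theorem holds over every local field \cite{Ra},
and we use its two-sided form. For a bounded linear cocycle $A^{(n)}_\omega$
with bounded inverse, it gives almost everywhere a measurable equivariant
splitting $\bigoplus E_i(\omega)$ and $\sigma$-invariant exponents
$\lambda_i(\omega)$ such that
$|A^{(n)}_\omega v|=e^{n\lambda_i+o(n)}|v|$ as $n\to\pm\infty$, uniformly for
$v\in E_i(\omega)$. Moreover $|\det A^{(n)}_\omega|$ and
$\|{\wedge}A^{(n)}_\omega\|$ grow with the exponents $\sum\lambda_i$ and
$\sum\max(\lambda_i,0)$. In such sums the exponents are counted with
multiplicity.

We denote by $\rho_X(\omega)$ and $\rho_\g(\omega)$ the value of
$\frac12\sum|\lambda_i(\omega)|$ for the cocycles $D_{x_0}g^{(n)}$ and
$\Ad g^{(n)}$, and by $\rho_X(\nu)$ and $\rho_\g(\nu)$ their integrals. Since
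$|\det\Ad|=1$,
\begin{equation}\label{eq:drift}
\tfrac1n\,\ell(g^{(n)})\longrightarrow\rho_\g(\omega)
\quad\text{almost everywhere and in $L^1(\nu)$.}
\end{equation}

Let $\cG$ be the $\sigma$-algebra generated by all the $g_n$, and let $C$ be a
compact set containing $x_0$ almost surely. For a finite Borel partition $\cQ$
of $C$, the \emph{$n$-name} of $\omega$ is the list of atoms
$(\cQ(x_0),\dots,\cQ(x_n))$. The \emph{fiber entropy} of $\nu$ is
\[
h(\nu):=\sup_\cQ h(\nu,\cQ),\qquad
h(\nu,\cQ):=\lim_{n\to\infty}\tfrac1nH(\text{$n$-name}\mid\cG),
\]
where $H$ is Shannon's entropy. It is the limit of $h(\nu,\cQ)$ when the
diameter of $\cQ$ tends to $0$. When $g_0$ takes finitely many values, the
Abramov--Rokhlin formula \cite{AR} bounds the Kolmogorov--Sinai entropy of the
shift:
\begin{equation}\label{eq:AR}
h_\nu(\sigma)\le h(\nu)+H(g_0).
\end{equation}

\begin{example}\label{ex:const}
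For $g$ acting linearly on $V$ with eigenvalues $\alpha_i$, set
$\rho_V(g):=\frac12\sum\bigl|\log|\alpha_i|\bigr|$. Let $\theta$ be a
compactly supported $g$-invariant probability measure on $X$, and $\nu$ the
law of $(g^nx,g)_{n\in\Z}$ when $x$ has law $\theta$. Then $h(\nu)$ is the
usual entropy $h_\theta(g)$ and $\rho_\g(\nu)=\rho_\g(g)$. We write
$\rho_X(g,\theta):=\rho_X(\nu)$. When $\theta$ is carried by a fixed point
$x$, the entropy is zero and $\rho_X(g,\theta)=\rho_{T_xX}(g)$.
\end{example}

\section{Volume along a trajectory}

We now measure the set of points which follow a given trajectory up to time
$n$. The result plays the part of the estimate near a fixed point in
\cite[Section 4.4]{BK1}.

\subsection{Estimate of $\vol_{g^{(n)}}(D_n^\pm)$}

Given $0<\eps<1$ and a positive function $r$ on $\Omega$, we set
\begin{align*}
D_n^-(\omega)&:=\{z\in X:\dist(g^{(j)}z,x_j)\le e^{-\eps n}
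 \text{ for }0\le j\le n\},\\
D_n^+(\omega)&:=\{z\in X:\dist(g^{(j)}z,x_j)\le r(\sigma^j\omega)
 \text{ for }0\le j\le n\}.
\end{align*}
The constants implied in $O(\eps)$ will depend only on $\dim X$ and $\dim G$.

\begin{proposition}\label{pro:vol}
Let $\nu\in\cM(X)$ and $0<\eps<1$. There is a measurable function $r>0$,
defined almost everywhere, with the following properties.\\
$a)$ The function $\log r\circ\sigma-\log r$ is bounded,
$\log r(\sigma^n\omega)=o(n)$, and the balls of center $x_0$ and radius
$r(\omega)$ lie in a fixed compact set.\\
$b)$ For almost every $\omega$ and all large $n$, one has
$D_n^-(\omega)\subset D_n^+(\omega)$ and
\[
\vol_{g^{(n)}}(D_n^\pm(\omega))=e^{-n(\rho_X(\omega)+O(\eps))}.
\]
\end{proposition}

\begin{proof}
{\it Charts}. Translating the charts of a finite atlas, we get for each $x$ in
the support of the law of $x_0$ a chart $\psi_x$, defined on a fixed ball of
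$\F^d$, with $\psi_x(0)=x$. These charts depend measurably on $x$, distort
distances and volumes by bounded factors, and their images lie in a compact
set and contain a ball of fixed radius around $x$. On a fixed smaller ball,
write
\[
\psi_{x_1}^{-1}\circ g_0\circ\psi_{x_0}=A_\omega+R_\omega ,
\]
where $A_\omega$ is the derivative at $0$. The maps $A_\omega^{\pm1}$ are
uniformly bounded, $R_\omega(0)=0$, and $R_\omega$ is $Mt$-Lipschitz on the
ball of radius $t$.

\smallskip
{\it Adapted norms}. Let $\F^d=\bigoplus E_i(\omega)$ be the Oseledets
splitting. Let $\eta=\eta(\omega)$ be the largest number in $(0,\eps]$ such
that all positive exponents are at least $5\eta$. For $v=\sum v_i$, set
\[
|v|_\omega:=\max_i\,\sup_{n\in\Z}\,
e^{-n\lambda_i-\eta|n|}\,|A^{(n)}_\omega v_i|.
\]
For these norms, $A_\omega$ multiplies the length of each vector of $E_i$ by a
factor between $e^{\lambda_i-\eta}$ and $e^{\lambda_i+\eta}$. One has
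$|v|\le d\,|v|_\omega$. Let $\kappa(\omega)\ge1$ be the least constant such
that $|v|_\omega\le\kappa(\omega)|v|$ for all $v$. The function
$\log\kappa\circ\sigma-\log\kappa$ is bounded. Hence
$\frac1n\log\kappa(\sigma^n\omega)$ converges by Birkhoff's theorem, and the
limit is $0$ by recurrence.

Let $\mathcal B_\omega:=\{v:|v|_\omega\le c_1\eta/\kappa(\omega)\}$. If the
constant $c_1$ is small, then $R_\omega$ is $\eta/2$-Lipschitz on
$\mathcal B_\omega$ from the norm $|\cdot|_\omega$ to the norm
$|\cdot|_{\sigma\omega}$, and $\|A_\omega^{-1}DR_\omega\|\le\eta/2$ on
$\mathcal B_\omega$. We set $r(\omega):=c_2\,\eta/\kappa(\omega)^2$, with
$c_2$ so small that $\psi_{x_0}(\mathcal B_\omega)$ contains the ball of
center $x_0$ and radius $r(\omega)$. This gives $a)$, and hence
$D_n^-\subset D_n^+$ for large $n$.

\smallskip
{\it Coordinates}. From now on the index $j$ stands for $\sigma^j\omega$. Let
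$E^u$ be the sum of the $E_i$ with $\lambda_i>0$ and $E^s$ the sum of the
others. Then $\|A_j|_{E^s}\|\le e^\eta$ and
$\|(A_j|_{E^u})^{-1}\|\le e^{-4\eta}$. Let $\mathcal D$ be the set of $v_0$
whose orbit $v_{j+1}=A_jv_j+R_j(v_j)$ satisfies $v_j\in\mathcal B_j$ for
$0\le j\le n$. It contains $\psi_{x_0}^{-1}(D_n^+)$. Consider on $\mathcal D$
the map
\[
\Psi(v_0):=(v_n^u,v_0^s)\in E^u_n\times E^s_0 .
\]
The orbits with $\Psi(v_0)=(\alpha,\beta)$ are the fixed points of the map
$(v_j)\mapsto(w_j)$ given by $w_n^u=\alpha$, $w_0^s=\beta$ and, for
$0\le j<n$,
\[
w_{j+1}^s=A_jv_j^s+R_j^s(v_j),\qquad
w_j^u=A_j^{-1}\bigl(v_{j+1}^u-R_j^u(v_j)\bigr).
\]
For the norm $\max_je^{-2\eta j}|v_j|_j$, this map is a strict contraction on
$\prod\mathcal B_j$, because $e^\eta+\eta/2<e^{2\eta}$ and
$e^{2\eta}+\eta/2<e^{4\eta}$. Therefore $\Psi$ is injective.

Let $t:=e^{-4\eps n}$. For large $n$, the ball of radius $t$ for this norm
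lies in $\prod\mathcal B_j$, and it is mapped into itself when
$|\alpha|_n\le t$ and $|\beta|_0\le t$. The fixed point then satisfies
$|v_j|\le d\,e^{-2\eps n}$, so it defines a point of $D_n^-$. Thus the images
of $D_n^-$ and $D_n^+$ under $\Psi\circ\psi_{x_0}^{-1}$ contain the ball of
radius $t$ of $E_n^u\times E_0^s$, and lie in its unit ball.

\smallskip
{\it Jacobians}. We normalize the Haar measures of $E_j^u$ and $E_j^s$ so that
the adapted unit balls have measure $1$. The maps $A_j+DR_j$ preserve the
cones $|v^s|\le|v^u|$. Hence the derivative of $v_n^u$ with respect to $v_0^u$
is a product of maps $A_j|_{E^u}(1+S_j)$ with $\|S_j\|\le\eta/2$. For large
$n$, the Jacobian of $\Psi$ is therefore $e^{n(\lambda^++O(\eps))}$ on
$\mathcal D$, where $\lambda^+:=\sum\max(\lambda_i,0)$. By a change of
variables, the sets $D_n^\pm$ have measure $e^{-n(\lambda^++O(\eps))}$.

The bound on $A_j^{-1}DR_j$ gives $J(g^{(n)},z)=e^{n(\sum\lambda_i+O(\eps))}$
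for $z\in D_n^+$. Since $\lambda^+-\frac12\sum\lambda_i=\rho_X(\omega)$, this
proves $b)$.
\end{proof}

\subsection{Partitions with thin boundaries}

\begin{lemma}\label{lem:thin}
Let $\nu\in\cM(X)$ and let $C$ be a compact neighborhood of the support of the
law of $x_0$. There are finite Borel partitions $\cQ$ of $C$, of arbitrarily
small diameter, such that for every $\eps$, almost every $\omega$ and all
large $n$,
\[
D_n^-(\omega)\subset
Q_n(\omega):=\{z:g^{(j)}z\in\cQ(x_j)\text{ for }0\le j\le n\}.
\]
\end{lemma}

\begin{proof}
Cover $C$ by finitely many small balls. Choose the radius of the ball of
center $z$ among the points of differentiability of the monotone function
$s\mapsto\nu(\dist(x_0,z)\le s)$, and let $\cQ$ be generated by these balls.
The probability that the ball of center $x_0$ and radius $t$ is not contained
in $\cQ(x_0)$ is $O(t)$. Since $\sum(n+1)e^{-\eps n}<\infty$, the
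Borel--Cantelli lemma applies.
\end{proof}

\section{Representations in $L^2(X)$}

\subsection{Criterion for temperedness of $L^2(X)$}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a semisimple group over a local field, $X$ a $G$-manifold and
$p\ge2$ a real number. Then:\\
$a)$ $L^2(X)$ is tempered $\iff$
$h(\nu)\le\rho_X(\nu)-\frac12\rho_\g(\nu)$ for every $\nu\in\cM(X)$.\\
$b)$ $L^2(X)$ is almost $L^p$ $\iff$
$h(\nu)\le\rho_X(\nu)-\frac1p\rho_\g(\nu)$ for every $\nu\in\cM(X)$.
\end{theorem}

We deduce it from four propositions, which are proved in the next four
sections. The first one is the direct implication.

\begin{proposition}\label{pro:upper}
If $L^2(X)$ is almost $L^p$, then $h(\nu)\le\rho_X(\nu)-\frac1p\rho_\g(\nu)$
for every $\nu\in\cM(X)$.
\end{proposition}

The converse uses two definitions.

\begin{definition}
A measure $\nu\in\cM(X)$ is \emph{diffuse with rate $\delta>0$} if there is
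$M$ such that, for all $n\ge2$, the law of $(x_0,g^{(n)})$ is bounded above by
\begin{equation}\label{eq:diffuse}
M\,e^{-\delta n}\,e^{-(1-1/p)\ell(g)}\,J(g,x)^{1/2}\,dx\,dg .
\end{equation}
\end{definition}

\begin{definition}
Let $(x_n,g_n,b_n)_{n\in\Z}$ be a stationary process such that $(x_n,g_n)$ has
law $\nu\in\cM(X)$ and $b_n$ stays in a compact subset of $G$. Set
\[
y_n:=b_n^{-1}x_n,\qquad q_n:=b_{n+1}^{-1}g_nb_n .
\]
If $q_0$ takes finitely many values, the law $\nu'\in\cM(X)$ of the trajectory
$(y_n,q_n)$ is called a \emph{recoding} of $\nu$.
\end{definition}

For $m\ge1$, let $\nu_m$ be the law of the trajectory
$(x_{mn},\,g_{mn+m-1}\cdots g_{mn})_{n\in\Z}$. If $\nu$ is diffuse with rate
$\delta$, then $\nu_m$ is diffuse with rate $m\delta$.

\begin{proposition}\label{pro:chain}
If $L^2(X)$ is not almost $L^p$, then $\cM(X)$ contains a diffuse measure.
\end{proposition}

\begin{proposition}\label{pro:recode}
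For every $\nu\in\cM(X)$, the measures $\nu_m$ have recodings for which
$H(q_0)=o(m)$ as $m\to\infty$.
\end{proposition}

\begin{proposition}\label{pro:lower}
If $\nu'$ is a recoding of a measure which is diffuse with rate $\delta$, then
$h_{\nu'}(\sigma)\ge\rho_X(\nu')-\frac1p\rho_\g(\nu')+\delta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part $a)$ is the case $p=2$ of part $b)$. In view of Proposition
\ref{pro:upper}, we may assume that $L^2(X)$ is not almost $L^p$, and we must
find a measure which violates the inequality. Proposition \ref{pro:chain}
gives a diffuse measure $\nu$, say with rate $\delta$. Let $\nu'$ be the
recoding of $\nu_m$ given by Proposition \ref{pro:recode}. By \eqref{eq:AR}
and Proposition \ref{pro:lower},
\[
h(\nu')\ge\rho_X(\nu')-\tfrac1p\rho_\g(\nu')+m\delta-o(m).
\]
It remains to take $m$ large.
\end{proof}

\subsection{Upper bound for the entropy}

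\begin{proof}[Proof of Proposition \ref{pro:upper}]
Take $C$ and $\cQ$ as in Lemma \ref{lem:thin}. Let $e^{-I_n(\omega)}$ be the
conditional probability, given $\cG$, of the $n$-name of $\omega$, and let
$w_n(\omega):=\vol_{g^{(n)}}(Q_n(\omega))$. Once the sequence $(g_j)$ is
fixed, distinct names give disjoint subsets $Q_n$ of $C\cap(g^{(n)})^{-1}C$.
Hence
\[
\E(e^{I_n}w_n\mid\cG)\le c_C(g^{(n)}).
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely
$e^{I_n}w_n\le n^2c_C(g^{(n)})$ for large $n$. We bound $w_n$ from below with
Lemma \ref{lem:thin} and Proposition \ref{pro:vol}, and $c_C(g^{(n)})$ from
above with Lemma \ref{lem:Lp} and \eqref{eq:drift}. Letting $\eps$ tend to
$0$, we get
\[
\limsup\tfrac1nI_n(\omega)\le\rho_X(\omega)-\tfrac1p\rho_\g(\omega).
\]
The functions $I_n/n$ are uniformly integrable, because
$\E(e^{I_n})\le(\#\cQ)^{n+1}$. We may therefore integrate, and obtain
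$h(\nu,\cQ)\le\rho_X(\nu)-\frac1p\rho_\g(\nu)$. Finally we let the diameter of
$\cQ$ tend to $0$.
\end{proof}

\subsection{A reversible Markov chain}\label{sec:chain}

The diffuse measure is a Doob transform of a random walk. The convolution
operator need not have an eigenfunction, so we use a compactly supported
subsolution.

\begin{proof}[Proof of Proposition \ref{pro:chain}]
By Lemma \ref{lem:Lp}, there are a symmetric weight $\mu$ and a number
$\lambda$ with $\widehat\mu<\lambda<\|T\|$, where $T:=\pi(\mu)$ is given by
\[
T\varphi(x)=\int_G\varphi(gx)\,J(g,x)^{1/2}\mu(g)\,dg .
\]
Set $\mathcal E(\varphi):=\langle T\varphi,\varphi\rangle-\lambda\|\varphi\|^2$.
Since $T$ is self-adjoint and preserves positivity, there is a continuous
compactly supported $\varphi_0\ge0$ with $\mathcal E(\varphi_0)>0$. Define
$\varphi_{n+1}:=\min(\varphi_n,\lambda^{-1}T\varphi_n)$ and
$u_n:=\varphi_n-\varphi_{n+1}\ge0$. One has
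$\langle\lambda\varphi_n-T\varphi_n,u_n\rangle=\lambda\|u_n\|^2$, so that
\[
\mathcal E(\varphi_{n+1})=\mathcal E(\varphi_n)+\lambda\|u_n\|^2
+\langle Tu_n,u_n\rangle\ge\mathcal E(\varphi_n).
\]
The decreasing limit $\varphi$ of the $\varphi_n$ is thus nonzero in $L^2(X)$.
It is bounded, has compact support, and satisfies $T\varphi\ge\lambda\varphi$.

Let $Z:=\langle T\varphi,\varphi\rangle$. The probability measure
\[
Z^{-1}\varphi(x)\,\varphi(gx)\,J(g,x)^{1/2}\mu(g)\,dx\,dg
\]
is invariant under the involution $(x,g)\mapsto(gx,g^{-1})$. It is therefore
the law of $(x_0,g_0)$ for a stationary reversible Markov chain, in which
$g_n$ is drawn with the density
$\varphi(gx_n)J(g,x_n)^{1/2}\mu(g)/T\varphi(x_n)$. Let $\nu\in\cM(X)$ be the
law of this chain. The density of $(x_0,g_0,\dots,g_{n-1})$ is
\[
Z^{-1}\varphi(x_0)\,\varphi(x_n)\,J(g^{(n)},x_0)^{1/2}
\prod_{0<j<n}\frac{\varphi(x_j)}{T\varphi(x_j)}\prod_{0\le j<n}\mu(g_j).
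\]
Hence the density of $(x_0,g^{(n)})$ is at most
$M\lambda^{-n}J(g,x)^{1/2}\mu^{*n}(g)$. By Lemma \ref{lem:conv}, $\nu$ is
diffuse with rate $\log(\lambda/\widehat\mu)$.
\end{proof}

\subsection{Recoding in a minimal parabolic subgroup}\label{sec:recode}

Up to bounded errors, few elements $q$ of $P$ have $-\tau(q)$ close to
$\ell(q)$. We will move the increments of the trajectory among these elements.

\begin{proof}[Proof of Proposition \ref{pro:recode}]
In this proof the constants do not depend on $m$. Let $W$ be a compact
symmetric neighborhood of $e$ in $P$, and $\Sigma$ a maximal subset of $P$
such that the sets $Wq$, $q\in\Sigma$, are disjoint. Then $\Sigma$ is locally
finite and $G=B\Sigma$, where $B:=KW^2$. The left Haar measure of $Wq$ in $P$
is proportional to $e^{-\tau(q)}$. On right $K$-invariant functions,
integration on $G$ is integration for this left Haar measure. Thus
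\eqref{eq:haar} gives
\begin{equation}\label{eq:kraft}
\sum_{q\in\Sigma,\ \ell(q)\le R}e^{-\ell(q)-\tau(q)}\le M(1+R)^M .
\end{equation}

Let $(x_n,g_n)$ have law $\nu_m$, and fix an integer $L\ge 1$. By
\eqref{eq:cartan}, we can choose measurably $b_0\in K$ with
$\tau(g^{(L)}b_0)\le-\ell(g^{(L)})+M$. We then choose inductively, for
$n\ge0$, measurable $b_{n+1}\in B$ and $q_n\in\Sigma$ such that
\begin{equation}\label{eq:rec}
g_nb_n=b_{n+1}q_n .
\end{equation}
One has $\ell(q_n)\le\ell(g_n)+M\le Mm$, so that $q_n$ stays in a finite set.
Since $g^{(L)}b_0=b_Lq_{L-1}\cdots q_0$, one also has
\begin{equation}\label{eq:sumtau}
\sum_{0\le n<L}\tau(q_n)\le-\ell(g^{(L)})+M .
\end{equation}

Average the first $L$ shifts of the law of $(x_n,g_n,b_n,q_n)_{n\ge0}$, and
take a weak limit along a sequence $L\to\infty$. We obtain a stationary
process, which we extend to $n\in\Z$. It satisfies \eqref{eq:rec}, and
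$(x_n,g_n)$ still has law $\nu_m$. Hence it defines a recoding of $\nu_m$. By
\eqref{eq:sumtau} and \eqref{eq:drift},
\[
\E\,\tau(q_0)\le-m\rho_\g(\nu),\qquad
\E\,\ell(q_0)\le\int\ell(g^{(m)})\,d\nu+M=m\rho_\g(\nu)+o(m).
\]
Jensen's inequality and \eqref{eq:kraft} now give
\[
H(q_0)\le\E\bigl(\ell(q_0)+\tau(q_0)\bigr)+\log\bigl(M(1+Mm)^M\bigr)\le o(m).
\qedhere
\]
\end{proof}

\subsection{Lower bound for the entropy}

\begin{proof}[Proof of Proposition \ref{pro:lower}]
We write $\omega=(y_n,q_n)$ for a trajectory of law $\nu'$, and we work on an
invariant set of full measure. Let $C\subset X$ and $B\subset G$ be compact
sets which contain the $y_n$ and the $b_n$. Fix $\eps$, and let $r$ and
$D_n^+$ be given by Proposition \ref{pro:vol} for $\nu'$. Fix $r_0>0$ and set
$\Lambda:=\{r\ge r_0\}$.

\smallskip
{\it Step 1: Ma\~n\'e's partition}. Let $N$ be the first return time to
$\Lambda$. It is integrable on $\Lambda$. Choose $\beta>0$ which bounds
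$|\log r\circ\sigma-\log r|$ and such that all the values of $q_0$ are
$e^\beta$-Lipschitz on $C$. For each $k\ge1$, cut $C$ into at most
$Me^{2\beta dk}$ pieces of diameter at most $\frac12r_0e^{-2\beta k}$. Let
$\cP$ be the partition of $\Omega$ which records the value of $q_0$, whether
$\omega\in\Lambda$, and, if so, the value $k$ of $N$ and the piece containing
$y_0$. It has finite entropy because $N$ is integrable.

Let $\cP_n(\omega)$ be the atom of $\bigvee_{j=0}^n\sigma^{-j}\cP$ containing
$\omega$. For $\omega\in\Lambda$ and $(y_j',q_j')_{j\in\Z}$ in
$\cP_n(\omega)$, one has
\begin{equation}\label{eq:mane}
q_j'=q_j\quad\text{and}\quad
\dist(y_j',y_j)\le\tfrac12r(\sigma^j\omega)\qquad\text{for }0\le j\le n.
\end{equation}
Indeed, let $i\le j$ be the last time with $\sigma^i\omega\in\Lambda$, and let
$k:=N(\sigma^i\omega)>j-i$. Then $\dist(y_j',y_j)\le\frac12r_0e^{-\beta k}$,
while $r(\sigma^j\omega)\ge r_0e^{-\beta k}$.

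\smallskip
{\it Step 2: a cover of $B$}. Fix a typical $\omega\in\Lambda$ and a large
$n$. Apply Proposition \ref{pro:vol} to the action of $G$ on itself by
conjugation, which preserves the Haar measure, and to the trajectory
$(e,q_j)$. It shows that the set
\[
U:=\{u\in G:\dist(q^{(j)}u\,(q^{(j)})^{-1},e)\le e^{-\eps n}
\text{ for }0\le j\le n\}
\]
has measure $e^{-n(\rho_\g(\omega)+O(\eps))}$. Take a maximal family of
disjoint translates $cU$ with $c\in B$. It has at most
$e^{n(\rho_\g(\omega)+O(\eps))}$ members, and the sets $cUU^{-1}$ cover $B$.

\smallskip
{\it Step 3: the measure of an atom}. Let $(x_j',g_j',b_j')$ be a sample of
the stationary process which defines $\nu'$. For $c$ as in Step 2, consider
the event that the recoded trajectory $(y_j',q_j')$ lies in $\cP_n(\omega)$
and that $b_0'=cu$ with $u\in UU^{-1}$. The elements
$q^{(j)}u\,(q^{(j)})^{-1}$, $0\le j\le n$, move the points of $C$ by at most
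$Me^{-\eps n}$, which is less than $\frac12r(\sigma^j\omega)$ for large $n$.
By \eqref{eq:mane}, the point $uy_0'$ belongs to $D_n^+(\omega)$. Therefore,
on this event,
\[
x_0'=cuy_0'\in cD_n^+(\omega),\qquad
g'^{(n)}=b_n'\,q^{(n)}u^{-1}c^{-1}\in B'q^{(n)}c^{-1},
\]
where $B'$ is a fixed compact neighborhood of $B$.

For $z\in D_n^+(\omega)$ and $g\in B'q^{(n)}c^{-1}$, one has
$\ell(g)\ge\ell(q^{(n)})-M$. One also has $J(g,cz)\le MJ(q^{(n)},z)$, because
$z$ and $q^{(n)}z$ stay in a fixed compact set. By \eqref{eq:diffuse}, our
event has probability at most
\[
M\,e^{-\delta n}\,e^{-(1-1/p)\ell(q^{(n)})}\,\vol_{q^{(n)}}(D_n^+(\omega)).
\]
We sum over $c$, and use \eqref{eq:drift} and Proposition \ref{pro:vol}. This
gives, for almost every $\omega\in\Lambda$,
\[
\liminf_{n\to\infty}-\tfrac1n\log\nu'(\cP_n(\omega))\ge
\delta+\rho_X(\omega)-\tfrac1p\rho_\g(\omega)-O(\eps).
\]
By Fatou's lemma, $h_{\nu'}(\sigma)$ is at least the integral of the
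right-hand side over $\Lambda$. We let $r_0$ tend to $0$, and then $\eps$.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\section{Applications}

In the first two sections of this chapter we reduce the family of measures
that one has to test. In the last one we use the criterion to find invariant
vectors.

\subsection{Groups of rank one}

\begin{theorem}\label{thm:rank1}
Assume that $\mathbf G$ has $\F$-rank one, and let $a\in G$ be an element of a
maximal split torus with $\rho_\g(a)>0$. Let $X$ be a $G$-manifold and
$p\ge2$. Then $L^2(X)$ is almost $L^p$ if and only if
\[
h_\theta(a)\le\rho_X(a,\theta)-\tfrac1p\,\rho_\g(a)
\]
for every compactly supported $a$-invariant probability measure $\theta$ on
$X$.
\end{theorem}

The group $G$ acts properly on its symmetric space or its Bruhat--Tits tree.
This space is Gromov hyperbolic, $G$ is transitive on its oriented geodesic
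lines, and $a$ translates one of them. Let $o$ be a point fixed by $K$. To a
trajectory we attach the points $o_n:=(g^{(n)})^{-1}o$.

\begin{lemma}\label{lem:qg}
If $L^2(X)$ is not almost $L^p$, there is a diffuse measure for which the
sequences $(o_n)$ are almost surely quasi-geodesics, with uniform constants.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rank1}]
The direct implication follows from Theorem \ref{thm:main} and Example
\ref{ex:const}. Assume that $L^2(X)$ is not almost $L^p$, and let $\nu$, with
rate $\delta$, be given by Lemma \ref{lem:qg}. By the Morse lemma there is a
constant $R$ such that, for almost every trajectory, one can choose measurably
$u\in G$ and integers $s_n$ with
\[
\dist(o_n,ua^{-s_n}o)\le R,\qquad
k/R-R\le s_{n+k}-s_n\le Rk\quad(n\in\Z,\ k\ge1).
\]
The elements $b_n:=g^{(kn)}ua^{-s_{kn}}$ stay in a compact set. Averaging as
in Section \ref{sec:recode}, we get, for large $k$, a recoding $\nu'$ of
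$\nu_k$ with $q_n=a^{t_n}$ and $1\le t_n\le Rk$. We may assume that
$k\delta>\log(Rk)\ge H(t_0)$. Proposition \ref{pro:lower} then gives
\begin{equation}\label{eq:rk1}
h_{\nu'}(\sigma)-H(t_0)>\rho_X(\nu')-\tfrac1p\rho_\g(\nu').
\end{equation}

Let $\bar t:=\E\,t_0$, and form the tower $\{(\omega,i):0\le i<t_0\}$ over
$\nu'$. The map $(\omega,i)\mapsto a^iy_0$ sends its invariant probability
measure to a compactly supported $a$-invariant measure $\theta$. By Birkhoff's
theorem, $\rho_X(\nu')=\bar t\,\rho_X(a,\theta)$ and
$\rho_\g(\nu')=\bar t\,\rho_\g(a)$. The tower is generated by two factors,
namely $(X,\theta,a)$ and the tower over the process $(t_n)$. Abramov's
formula therefore gives $h_{\nu'}(\sigma)\le\bar t\,h_\theta(a)+H(t_0)$. By
\eqref{eq:rk1}, the measure $\theta$ violates the inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:qg}]
We start from the reversible chain $\nu$ of Section \ref{sec:chain}, with rate
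$\delta$, and we forbid backtracking. Let $\xi$ be the law of $(x_0,g^{(m)})$,
and $\xi_x$ the conditional law of $g^{(m)}$ given $x_0=x$. We call $(x,g)$ an
\emph{edge} at $x$, and $(gx,g^{-1})$ its reverse. The measure $\xi$ is
invariant under reversal.

The functions $c_C$ are bounded and $G$ has at most exponential growth. Hence,
by \eqref{eq:diffuse}, there is $s>0$ such that $\nu(\dist(o,o_m)<sm)$ tends
to $0$. Say that $g$ and $g'$ are \emph{close} if the Gromov product
$(g^{-1}o\,|\,g'^{-1}o)_o$ exceeds $sm/4$. The sequence
$d_m:=\E\dist(o,o_m)$ is subadditive, so that
$\E(o_{-m}|o_m)_o=d_m-\frac12d_{2m}=o(m)$. Given $x_0$, the elements $g^{(m)}$
and $g^{(-m)}$ are independent, with the same law $\xi_{x_0}$. It follows that
the set of edges $(x,g)$ such that
\[
\dist(o,go)<sm\quad\text{or}\quad
\xi_x\{g':g'\text{ is close to }g\}>\tfrac1{100}
\]
has a $\xi$-measure which tends to $0$ as $m\to\infty$.

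Remove these edges and their reverses. Then, repeatedly, at each point $x$
where the remaining edges have $\xi_x$-measure less than $\frac14$, remove
them and their reverses. This happens at most once at each point, so it
removes a total mass at most $\frac12$. For large $m$, we are left with a set
$S$ of edges, of positive measure and invariant under reversal, whose nonempty
fibers $S_x$ satisfy $\xi_x(S_x)\ge\frac14$. Let $\xi_x'$ be the normalized
restriction of $\xi_x$ to $S_x$.

On bounded functions on $S_x$, the operator
\[
\mathcal Cf(g):=\int_{g'\text{ close to }g}(f(g)+f(g'))\,d\xi_x'(g')
\]
has norm at most $\frac8{100}$. By iteration, the equation
$f=\frac12+\mathcal Cf-\frac12\int\mathcal Cf\,d\xi_x'$ has a solution with
$0\le f\le1$, which depends measurably on $x$. It satisfies
$f+\int f\,d\xi_x'-\mathcal Cf=1$. Set $k_x(g,g'):=0$ if $g$ and $g'$ are
close, and $k_x(g,g'):=f(g)+f(g')$ otherwise. This kernel is symmetric, is at
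most $2$, and has integral $1$ in each variable for $\xi_x'$.

Define a new chain: $(x_0,g_0)$ has law $\xi|_S/\xi(S)$, and $g_n$ is drawn
with the law $k_{x_n}(g_{n-1}^{-1},g)\,d\xi'_{x_n}(g)$. It is stationary,
because both the reversal and the kernels $k_x$ preserve $\xi|_S$. Its
transition laws are at most $8\,\xi_{x_n}$, so it is diffuse with rate
$m\delta-\log8$ when $m$ is large. For this chain the distances
$\dist(o_n,o_{n+1})$ lie between $sm$ and $Mm$, and
$(o_{n-1}|o_{n+1})_{o_n}\le sm/4$. When $m$ is large compared with the
hyperbolicity constant, such sequences are uniform quasi-geodesics.
\end{proof}

\begin{example}
Let $\Gamma$ be a discrete subgroup of $G=SO(n,1)$, $n\ge2$, acting on a
manifold $Y$ by $C^2$ diffeomorphisms, and let $X=(G\times Y)/\Gamma$. Then
$L^2(X)$ is tempered if and only if every compactly supported invariant
probability measure of the unit speed frame flow on $X$ satisfies
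\[
h\le\tfrac{n-1}2+\tfrac12\int\textstyle\sum|\lambda_i^Y|,
\]
where the $\lambda_i^Y$ are the exponents along $Y$. When $Y$ is a point and
$\Gamma$ is nonelementary, the supremum of $h$ is the critical exponent
\cite{OP}, and one finds the classical condition
$\delta_\Gamma\le\frac{n-1}2$ of \cite{Su}.
\end{example}

\subsection{Algebraic actions}

\begin{theorem}\label{thm:alg}
Let $V$ be an algebraic representation of $\mathbf G$, let $\mathbf X$ be a
smooth, equidimensional, locally closed, $\mathbf G$-stable subvariety of
$\PP(V)$, and let $X$ be a $G$-stable open subset of $\mathbf X(\F)$. Then,
for every real $p\ge2$,
\[
L^2(X)\text{ is almost }L^p\iff
\rho_\g(g)\le p\,\rho_{T_xX}(g)\ \text{ whenever }gx=x .
\]
\end{theorem}

\begin{proof}
The direct implication follows from Theorem \ref{thm:main} and Example
\ref{ex:const}. Conversely, assume the inequality at all fixed points, and let
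$\nu\in\cM(X)$. It is enough to show that $h(\nu)=0$ and
$\rho_\g(\nu)\le p\,\rho_X(\nu)$.

\smallskip
{\it Entropy}. We view $\nu$ as an element of $\cM(\PP(V))$, which does not
change $h(\nu)$, and we take $\cQ$ as in Lemma \ref{lem:thin}. The Oseledets
spaces $E_i$ of $g^{(n)}$ in $V$ are $\cG$-measurable. By Birkhoff's theorem,
the line $x_0$ has the same exponent in both directions of time, so it lies in
one of the $E_i$. On $\PP(E_i)$, the maps $g^{(j)}$, $0\le j\le n$, are
$e^{o(n)}$-Lipschitz. Choose, $\cG$-measurably, an $e^{-2\eps n}$-dense subset
of each $\PP(E_i)$ with at most $Me^{2\eps n\dim V}$ points. For large $n$,
one of these points lies in $D_n^-(\omega)\subset Q_n(\omega)$. Thus, with
probability tending to $1$, the $n$-name belongs to a $\cG$-measurable list of
at most $Me^{2\eps n\dim V}$ names. Hence $h(\nu,\cQ)\le2\eps\dim V$, and
$h(\nu)=0$.

\smallskip
{\it Exponents}. We approximate exponents by eigenvalues, in the spirit of
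\cite{Mo}. Let $E(\omega)$ be the top Oseledets space of $g^{(n)}$ in
$\wedge\g$, whose exponent is $\rho_\g(\omega)$, and let $E'(\omega)$ be the
sum of the other ones. By recurrence, for almost every $\omega$, there is a
sequence of times $n\to\infty$ along which $x_n\to x_0$ and
$E(\sigma^n\omega)\to E(\omega)$. The $G$-orbits in $X$ are locally closed
(\cite[Theorem 3.1.3]{Zi}, \cite[Appendix]{BZ}), so we can write $x_n=u_nx_0$
with $u_n\to e$. The element $\gamma_n:=u_n^{-1}g^{(n)}$ fixes $x_0$.

For large $n$ in this sequence, $\gamma_n$ preserves the cone of vectors
$v+v'\in E(\omega)\oplus E'(\omega)$ with $|v'|\le|v|$, and multiplies their
norms by at least $e^{n\rho_\g(\omega)-o(n)}$. The logarithm of its spectral
radius in $\wedge\g$ is $\rho_\g(\gamma_n)$. Hence
$\rho_\g(\gamma_n)\ge n\rho_\g(\omega)-o(n)$. On the other hand,
\[
\rho_{T_{x_0}X}(\gamma_n)\le
\log\|{\wedge}D_{x_0}\gamma_n\|-\tfrac12\log|\det D_{x_0}\gamma_n|
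=n\rho_X(\omega)+o(n).
\]
The assumption, applied to $\gamma_n$, gives
$\rho_\g(\omega)\le p\,\rho_X(\omega)$.
\end{proof}

When $X$ is a linear representation, Theorem \ref{thm:alg} extends
\cite[Theorem 3.2]{BK1}. When $X$ is homogeneous, it extends
\cite[Theorem 4.1]{BK1} as follows.

\begin{cor}
Let $\mathbf H$ be a smooth $\F$-subgroup of $\mathbf G$, with Lie algebra
$\h$, and let $H=G\cap\mathbf H(\F)$. For every real $p\ge2$, the
representation $L^2(G/H)$ is almost $L^p$ if and only if
$\rho_\g\le p\,\rho_{\g/\h}$ on a maximal split torus of $H$. In particular it
is tempered if and only if $\rho_\h\le\rho_{\g/\h}$ on this torus.
\end{cor}

Smoothness is no restriction, since one can replace $\mathbf H$ by the Zariski
closure of $\mathbf H(\F)$.

\begin{proof}
By Chevalley's theorem, Theorem \ref{thm:alg} applies to the open subset $G/H$
of $(\mathbf G/\mathbf H)(\F)$. It gives the condition
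$\rho_\g\le p\,\rho_{\g/\h}$ on $H$. By the Jordan decomposition, each element
of $H$ has a power whose eigenvalues, in all algebraic representations of
$\mathbf H$, have the same absolute values as those of an element of a split
torus. Finally, the maximal split tori are conjugate under $\mathbf H(\F)$
\cite[Theorem C.2.3]{CGP}.
\end{proof}

\begin{example}
In characteristic $2$, the split group $SO(2n,\F)$, $n\ge2$, is a subgroup of
$Sp(2n,\F)$. The weights of $\g/\h$ are the long roots. In the usual
coordinates, $\rho_{\g/\h}=2\sum|y_i|$ and
$\rho_\h=2\sum_{i<j}\max(|y_i|,|y_j|)$. Hence $L^2(Sp(2n,\F)/SO(2n,\F))$ is
almost $L^p$ if and only if $p\ge n$.
\end{example}

\subsection{Invariant probability measures in higher rank}

Let $G$ be a connected simple linear Lie group of real rank at least $2$.
There is a constant $p_G<\infty$ such that every unitary representation of $G$
without nonzero invariant vector is almost $L^{p_G}$. For $SL(n,\R)$ one can
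take $p_G=2n-2$ (see \cite{Oh}). This yields a gap in Ruelle's inequality,
comparable to Nevo's gap for the Furstenberg entropy \cite{Ne}.

\begin{cor}\label{cor:gap}
Let $X$ be a $G$-manifold. Assume that some $g\in G$ has a compactly supported
invariant probability measure $\theta$ with
\[
h_\theta(g)>\rho_X(g,\theta)-\rho_\g(g)/p_G .
\]
Then $G$ preserves an absolutely continuous probability measure on $X$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $L^2(X)$ is not almost $L^{p_G}$. So it contains an
invariant unit vector $\varphi$, and the measure $|\varphi|^2dx$ is invariant.
\end{proof}

\begin{example}
For $G=SL(n,\R)$, $n\ge3$, Corollary \ref{cor:gap} is sharp. The group $G$
preserves no probability measure on $X=\PP(\R^n)$. The element
$g=\operatorname{diag}(e^t,1,\dots,1,e^{-t})$, $t>0$, fixes the second
coordinate line $x$, and one has $\rho_{T_xX}(g)=t$ and $\rho_\g(g)=(2n-2)t$.
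For the Dirac mass at $x$, the two sides of the inequality are therefore
equal.
\end{example}

\end{document}
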